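\documentclass{amsart}
\usepackage{amssymb,epigraph}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\L{\Lambda}
\def\NN{\mathcal N}
\def\CC{\mathcal C}
\def\e{\varepsilon}
\def\sm{\smallsetminus}
\def\supp{\operatorname{supp}}
\def\capa{\operatorname{cap}}
\let\le\leqslant
\let\ge\geqslant

\title[]{The measure of maximal entropy of a K3 surface automorphism
is never supported on a Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the support of the measure of maximal entropy for automorphisms of
positive entropy of complex projective K3 surfaces, and prove that it always
contains a non-trivial continuum. As a consequence, a projective surface on
which such a support is totally disconnected is rational. No hyperbolicity of
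the support is assumed. The proof compares the rates at which Brownian motion
escapes from the support inside stable and unstable manifolds.
\end{abstract}

\maketitle

\setlength\epigraphwidth{.7\textwidth}
\epigraph{On sera frapp\'e de la complexit\'e de cette figure, que je ne
cherche m\^eme pas \`a tracer.}{H.~Poincar\'e, ``Les m\'ethodes nouvelles de
la m\'ecanique c\'eleste''}

\section{Introduction}

By the {\it small Julia set} $J^*$ of an automorphism of positive entropy of a
smooth complex projective surface we mean the support of its unique measure of
maximal entropy, $\mu$. A {\it continuum} is a compact connected set with more
than one point. Our other conventions are collected in
Section~\ref{conventions}.

\subsection{Prologue}
On a K3 surface $X$, the measure $\mu$ is the canonical volume for the Kummer
examples, and it is singular in all other cases \cite{CD,FT1}. Its support is
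much less understood. Cantat asked about the size of $J^*$ in
\cite[Questions 3.4]{Ca4}. Filip and Tosatti conjectured that $J^*=X$ if $X$ is
projective (see \cite[Conjecture 7.3]{To} and \cite{FT2}; McMullen's Siegel
disks \cite{Mc} exclude this in the non-projective case). Recently Cao
\cite{Cao} disproved the conjecture by constructing Herman rings.

This leaves the opposite question, of how small $J^*$ can be. To our knowledge,
the only general lower bound available is that $J^*$ has positive Hausdorff
dimension, since the Green currents have H\"older potentials \cite{DS}. In
particular, it was not known whether $J^*$ can be a Cantor set. There is no
local obstruction: the H\'enon map $(x,y)\mapsto(x^2+c-y,x)$ preserves
$dx\wedge dy$, and its small Julia set is a horseshoe when $|c|$ is large. We
show that on a projective K3 surface the answer is negative.

The closest earlier results concern H\'enon maps. For them, Dujardin proved
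that $J^*$ carries all but some obvious invariant measures \cite{Du2}, and that
it is the whole Julia set if it is hyperbolic \cite{Du3}.

\subsection{On the topological side}

\begin{theorem}\label{main}
Let $f$ be an automorphism of positive entropy of a complex projective K3
surface. Then $J^*$ contains a continuum. Moreover, such a continuum can be
found in the stable or in the unstable manifold of a point of a horseshoe.
\end{theorem}

In particular, $J^*$ has Hausdorff dimension at least $1$, and $f|_{J^*}$ is
not topologically conjugate to a subshift.

\begin{theorem}\label{rational}
If a smooth complex projective surface has an automorphism of positive entropy
whose small Julia set is totally disconnected, then the surface is rational.
\end{theorem}

\subsection{On the potential-theoretic side}
We argue by contradiction, starting from the negation of Theorem~\ref{main}.

\smallskip
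{\bf Assumption A.} {\it For each point $x$ of each horseshoe, the traces of
$J^*$ on $W^u(x)\cong\C$ and on $W^s(x)\cong\C$ are totally disconnected.}
\smallskip

The unstable manifold of a point $x$ of a horseshoe $\L$ contains three closed
sets $Z\subset K\subset J$. These are the trace of $\L$, the support of the
slice of the Green current $T^+$, and the trace of $J^*$. For each of them we
consider the probability that a Brownian path, started at distance
$\|Df^n|_{E^u_x}\|^{-1}$ from $x$, gets to distance $1$ without meeting the
set. Given an invariant measure $m$ on $\L$, these probabilities decay with
exponential rates $p^u_Z(m)\le p^u_K(m)\le p^u_J(m)$, which we call {\it escape
rates} (see Section~\ref{rates}). The rates $p^s_Z,p^s_K,p^s_J$ are defined in
the same way by means of $f^{-1}$. Horseshoes and Markov measures are
understood below as in Section~\ref{horseshoes}.

\begin{theorem}\label{gap}
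Under assumption A, for each horseshoe and each Markov measure $m$ on it,
$$
p^s_Z(m)\le p^u_K(m)-\tfrac13\min\{h(m),p^u_K(m)\},\qquad
p^u_Z(m)\le p^s_K(m)-\tfrac13\min\{h(m),p^s_K(m)\}.
$$
\end{theorem}

If we had $Z=K$, these two inequalities would contradict each other. To deduce
Theorem~\ref{main}, we enlarge the horseshoe so that the rates of $Z$ approach
those of $K$.

Theorem~\ref{gap} comes from the following mechanism. Poincar\'e recurrence
forces $T^+$ to have mass arbitrarily close to $W^u(x)$, even over the
complement of $K$. There $T^+$ does not cross most of the nearby unstable
manifolds of $\L$. They form a barrier, along which the mass can be carried
toward $\L$. If the barrier is too strong, the dynamics then pushes this mass
closer and closer to the unstable manifolds, which is impossible.

\subsection{Plan of the paper}
In Section~\ref{prelim} we recall the facts we need on Green currents and
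horseshoes, and draw some consequences of Brody's lemma. In
Section~\ref{thickness} we show that heteroclinic points are thick in $K$, in
the sense of capacity. The escape rates are introduced in
Section~\ref{escape}. In Section~\ref{transport} we construct the barriers and
prove an inequality for the transport of mass. Section~\ref{proof-gap} is
devoted to Theorem~\ref{gap}, and Section~\ref{proof-main} to
Theorems~\ref{main} and~\ref{rational}. In the concluding remarks we indicate
what is left open.

\subsection{Notation and conventions}\label{conventions}
We denote by $\D(z,r)$ the open disc in $\C$ with center $z$ and radius $r$,
and put $\D_r=\D(0,r)$, $\D=\D_1$. For a disc $B$, we denote by $kB$ the
concentric disc that is $k$ times larger. The logarithmic capacity is denoted
by $\capa$. The {\it $\kappa$-content} of a set is the infimum of
$\sum r_j^\kappa$ over its coverings by discs of radii $r_j$. The entropy of an
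invariant probability measure $m$ is denoted by $h(m)$. Products of currents
with bounded potentials are taken in the sense of \cite{BT}. The letters
$c,C,\kappa$ stand for positive constants that may change from line to line.
Until Section~\ref{proof-rational}, $X$ is a projective K3 surface and $f$ is
an automorphism of $X$ of entropy $\log\lambda>0$.

\section{Preliminaries}\label{prelim}

\subsection{Green currents}
The following facts are proved in \cite{Ca2,DS,Du1}, after \cite{BLS} in the
H\'enon case. See the survey \cite[Sections 5 and 6]{Ca3}.

\begin{theorem}\label{green}
There exist closed positive currents $T^\pm$ with continuous local potentials
such that $f^*T^\pm=\lambda^{\pm1}T^\pm$. Their classes $\theta^\pm$ are nef,
lie in $\operatorname{NS}(X)\otimes\mathbb R$, and satisfy
$\theta^+\cdot\theta^-=1$. Furthermore:
\begin{enumerate}
\item The measure $\mu=T^+\wedge T^-$ is hyperbolic.
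\item For each holomorphic map $\xi:\D\to X$ and each real
$\psi\in C_c^\infty(\D)$, the currents $\lambda^{-n}(f^n\xi)_*(\psi^2[\D])$
converge to $\bigl(\int\psi^2\,\xi^*T^+\bigr)\,T^-$.
\item Each saddle periodic point that does not lie on a periodic curve belongs
to $J^*$.\qed
\end{enumerate}
\end{theorem}

Put $T=T^++T^-$ and $\theta=\theta^++\theta^-$. Let $E$ be the union of the
irreducible curves orthogonal to $\theta$. It is an invariant curve, possibly
empty, and it contains all the periodic curves.

The nef cone of $X$ is rational polyhedral near the big class $\theta$. Hence
$\theta$ is a positive combination of nef and big integral classes, each of
which is orthogonal to the same curves as $\theta$. By \cite{SD}, the triples
of these classes define a morphism $\pi$ from $X$ to a product of projective
spaces, which contracts the connected components of $E$ to distinct points and
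is an isomorphism onto its image elsewhere. Thus
$T=\pi^*\Theta+dd^c\varphi$, where $\Theta$ is a K\"ahler form on the product
and $\varphi$ is continuous. On $E$ the function $\varphi$ is subharmonic,
hence locally constant. So it descends to a continuous function on $\pi(X)$.

\subsection{Discs of small mass}
The first lemma is a version of an argument of Dinh and Sibony, also used in
\cite{Mo,CD}. The second is modeled on the uniform perfectness of Julia sets
\cite{MR}.

\begin{lemma}\label{brody}
There exist $\e_0,C>0$ such that $\|(\pi\xi)'(0)\|\le C$ for each holomorphic
map $\xi:\D\to X$ with $\int_\D\xi^*T\le\e_0$.
\end{lemma}

\begin{proof}
Otherwise, Brody--Zalcman rescaling gives a non-constant entire curve
$\eta:\C\to\pi(X)$ for which $\eta^*\Theta+dd^c(\varphi\circ\eta)$ is a
positive measure of mass at most $\e_0$. Since $\varphi$ is bounded, Jensen's
formula gives $\int_\C\eta^*\Theta\le\e_0$. An entire curve of finite area is
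rational, and the areas of rational curves are bounded from below. For small
$\e_0$ this is a contradiction.
\end{proof}

\begin{lemma}\label{reverse}
There exists $\kappa>0$ such that, for each holomorphic map $\xi:\C\to X$ with
$\xi^*T^-=0$, the measure $\nu=\xi^*T^+$ satisfies
\begin{equation}\label{rev}
\nu(\D(z,r))\le2\,(r/R)^\kappa\,\nu(\D(z,R)),\qquad z\in\C,\quad 0<r\le R.
\end{equation}
\end{lemma}

\begin{proof}
It is sufficient to find $A>2$, independent of $\xi$, such that
$\nu(\D)\le\frac12\nu(\D_A)$. Composing $\xi$ with $f^n$, $n\in\mathbb Z$,
multiplies $\nu$ by $\lambda^n$. So we may suppose that
$\e_0/\lambda<\nu(\D_A)\le\e_0$. By Lemma~\ref{brody}, the derivative of
$\pi\xi$ on $\D_2$ is $O(1/A)$. Since $\varphi$ is uniformly continuous on
$\pi(X)$, both the area of $\pi\xi(\D_2)$ and the oscillation of
$\varphi\circ\xi$ on $\D_2$ tend to $0$ as $A\to\infty$, uniformly in $\xi$.
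Hence $\nu(\D)\le\e_0/2\lambda$ for large $A$.
\end{proof}

\begin{lemma}\label{recurrence}
If $T^+$ vanishes near a point $q\notin E$, then the derivatives of
$\pi f^{-n}$ at $q$, $n\ge0$, are bounded.
\end{lemma}

\begin{proof}
Near $q$ we have $(f^n)^*T=\lambda^{-n}T^-$. So, by Lemma~\ref{brody}, the maps
$\pi f^n$, $n\ge0$, are uniformly Lipschitz on a small ball $U\ni q$ whose
closure misses $E$. Since $f$ preserves the canonical volume, recurrent points
are dense. Let $y$ be close to $q$, with $f^{n_j}(y)\to y$ and $n_j\to+\infty$.
The maps $f^{n_j}$ send a ball of fixed radius around $y$ into $U$, have
bounded derivatives there, and preserve volume. Hence, for large $j$, their
inverses send a ball $U'$ around $y$ into $U$, where the radius of $U'$ does
not depend on $y$. We choose $y$ so that $q\in U'$. On $U'$, the current
$T^-=\lambda^{-n_j}(f^{-n_j})^*T^-$ has potentials tending to $0$. Thus $T=0$
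near $q$, and it remains to apply Lemma~\ref{brody} once more.
\end{proof}

\subsection{Thick sets}\label{thick-sets}
We call a Borel set $Y\subset\C$ {\it thick at $z$ on the scales $[r,R]$} if
$\capa(Y\cap\D(z,s))\ge cs$ for $r\le s\le R$. In this case a Brownian path
started in $\D(z,s)$ meets $Y$ before leaving $\D(z,4s)$ with a probability
bounded from below. Therefore each subharmonic function $v\le1$ on $\D(z,R)$
that is non-positive quasi-everywhere on $Y$ satisfies
\begin{equation}\label{decay}
v\le C\,(r/R)^\kappa\quad\text{on }\D(z,r),
\end{equation}
where $C$ and $\kappa$ depend only on $c$.

The capacity bound holds if $Y\cap\D(z,s)$ carries a probability measure that
gives mass at most $C(s'/s)^\kappa$ to each disc of radius $s'$. By Frostman's
lemma, it holds if the $\kappa$-content of $Y\cap\D(z,s)$ is at least
$cs^\kappa$. We refer to \cite{R} for potential theory in the plane.

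\subsection{Horseshoes}\label{horseshoes}
A {\it horseshoe} is a locally maximal hyperbolic set of saddle type on which
$f$ is conjugate to a transitive subshift of finite type of positive entropy.
Since $\mu$ is hyperbolic, horseshoes exist \cite{K}. Passing to a subset and
replacing $f$ by an iterate, we fix a horseshoe $\L_0$ that misses $E$ and
contains a fixed point. {\it From now on we consider only horseshoes $\L$ that
contain $\L_0$.} All of them are mixing.

The unstable and stable manifolds of the points $x\in\L$ have injective
holomorphic parametrizations $\xi^u_x,\xi^s_x:(\C,0)\to(X,x)$, continuous in
$x$, such that
$$
f\xi^u_x(z)=\xi^u_{fx}(a_xz),\qquad f\xi^s_x(w)=\xi^s_{fx}(b_xw),\qquad
|a_x|>1>|b_x|.
$$
We put $a_n(x)=a_xa_{fx}\cdots a_{f^{n-1}x}$ and define $b_n(x)$ likewise. Note
that $(\xi^u_x)^*T^-=0$. Indeed, $f^{-n}$ multiplies the $T^-$-mass of an
unstable disc by $\lambda^n$, while it shrinks the disc. Similarly,
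$(\xi^s_x)^*T^+=0$.

By a {\it Markov measure} we mean an invariant one-step Markov measure of full
support for some coding of $\L$. Each invariant measure $m$ on $\L$ is a weak
limit of Markov measures $m_j$ with $\liminf h(m_j)\ge h(m)$. To obtain them,
mix $m$ with a small proportion of a measure of full support, and take the
Markov chain that has the same distribution of words of length $j$.

For a Markov measure, we denote by $\sigma_x$ its conditional measure on the
set of points that have the same symbols as $x$ at all times $\ge0$. Suppose
that the parametrizations are so slow that this set contains
$\L\cap\xi^s_x(\D_4)$, and view $\sigma_x$ as a measure in the parameter $w$.
By bounded distortion, a disc centered on $\L$ lies between two cylinders whose
lengths differ by a bounded amount. Therefore, if $|w|\le1$,
$\xi^s_x(w)\in\L$, and $r\le R\le1$, then
\begin{equation}\label{markov}
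\sigma_x(\D(w,1))\ge c,\qquad
c\,(r/R)^C\le\frac{\sigma_x(\D(w,r))}{\sigma_x(\D(w,R))}\le C\,(r/R)^\kappa.
\end{equation}
The same holds for unstable manifolds.

\begin{lemma}\label{enlarge}
Each horseshoe $\L$ is contained in $J^*$. There exist horseshoes
$\L\subset\L_1\subset\L_2\subset\dots$ whose union contains all points of
transversal intersection of $W^u(x)$ with $W^s(x')$, for all $x,x'\in\L$.
\end{lemma}

\begin{proof}
The closed invariant set $\L\cap E$ misses $\L_0$, so it is nowhere dense in
$\L$. Hence the periodic points outside $E$ are dense in $\L$, and the first
claim follows from Theorem~\ref{green}(3).

Let $Q_j$ be the set of points at which two discs $\xi^u_x(\overline\D_j)$ and
$\xi^s_{x'}(\overline\D_j)$, with $x,x'\in\L$, meet at an angle $\ge1/j$. It is
compact and totally disconnected, and its iterates tend uniformly to $\L$ in
both time directions. Take the union of these iterates with the previously
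constructed horseshoe. This union is compact, totally disconnected, chain
transitive, and, by the inclination lemma, hyperbolic. It is conjugate to a
subshift, and by shadowing its sufficiently fine approximations of finite type
embed in $X$ as locally maximal hyperbolic sets (see \cite{An}). These
approximations are transitive, and we take one of them as $\L_j$.
\end{proof}

\section{Thickness of heteroclinic intersections}\label{thickness}

For a holomorphic map $\xi$ from a disc or from $\C$ to $X$, we denote by
$Y(\xi)$ the set of parameters at which $\xi$ meets transversally the stable
manifold of a point of $\L_0$. This set is $\sigma$-compact, and
$Y(f\xi)=Y(\xi)$. All statements of this section have counterparts for
$f^{-1}$.

\subsection{Existence of intersections}

\begin{lemma}\label{in-support}
$Y(\xi)\subset\supp\xi^*T^+$.
\end{lemma}

\begin{proof}
If $\xi^*T^+$ vanishes near $\zeta$, then the derivatives
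$(\pi f^n\xi)'(\zeta)$, $n\ge0$, are bounded by Lemma~\ref{brody}. For
$\zeta\in Y(\xi)$ they tend to infinity, since $\L_0$ misses $E$.
\end{proof}

The next argument follows \cite[Sections 6 and 9]{BLS}.

\begin{lemma}\label{intersect}
There exists $\kappa>0$ with the following property. If $\xi:\D\to X$ satisfies
$\xi^*T^+\ne0$, then the $\kappa$-content of $Y(\xi')$ has a positive lower
bound for all $\xi'$ sufficiently close to $\xi$.
\end{lemma}

\begin{proof}
Near a point of $\L_0$, choose coordinates $(z,w)$ in which a family of local
stable manifolds of $\L_0$ consists of disjoint graphs $z=\phi_y(w)$, with
$\phi_y:\D\to\D_{1/2}$ and $\phi_y(0)=y$. Here the points $(y,0)\in\L_0$ run
over a Cantor set. By \eqref{markov}, this set carries a measure $\sigma$ that
gives mass at most $Cr^{3\kappa}$ to discs of radius $r$, for some $\kappa>0$.
Harnack's inequality, applied to $-\log|\phi_y-\phi_{y'}|$, gives
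\begin{equation}\label{holder}
|\phi_y(w)-\phi_{y'}(w)|\ge|y-y'|^3\quad\text{for }|w|\le1/2.
\end{equation}
Hence $v=\int\log|z-\phi_y(w)|\,d\sigma(y)$ is continuous on
$U=\D\times\D_{1/2}$. By Lemma~\ref{in-support} for $f^{-1}$, the current $T^-$
has positive mass on each graph near $w=0$. So
$\int\chi\,dd^cv\wedge T^->0$ for some test function $\chi\ge0$ on $U$.

Choose $\psi\in C_c^\infty(\D)$ with $\int\psi^2\,\xi^*T^+=1$, and put
$\xi_n=f^n\xi$. Integration by parts and the Cauchy--Schwarz inequality give
$$
\lambda^{-n}\!\int\psi^2\,(\chi\circ\xi_n)\,dd^c(v\circ\xi_n)
=\lambda^{-n}\!\int\psi^2\,\xi_n^*(v\,dd^c\chi)+O(\lambda^{-n/2}).
$$
By Theorem~\ref{green}(2), this tends to $\int\chi\,dd^cv\wedge T^->0$. So, for
some $n$, the function $v\circ\xi_n$ is not harmonic on some component of
$\xi_n^{-1}(U)$. On this component at most one of the functions
$F_y=(z-\phi_y(w))\circ\xi_n$ vanishes identically. Therefore some $F_y$ has an
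isolated zero, say of order $k$.

For $y'\ne y$ close to $y$, the difference $G=F_y-F_{y'}$ is small and has no
zeros. So $|G'|\le C|G|\log(1/|G|)$ near the zero of $F_y$. At a nearby zero of
$F_{y'}$ we have $|F_y'|\ge c|G|^{1-1/k}>|G'|$, so this zero is simple. It
persists when $y'$ and $\xi$ vary slightly. By \eqref{holder}, the zeros that
correspond to $y'$ and $y''$ are at distance at least $c|y'-y''|^3$. Thus they
carry a measure of definite mass that gives mass at most $Cr^\kappa$ to discs
of radius $r$.
\end{proof}

\subsection{Thickness on all scales}
In this subsection we fix $\kappa\le1$ for which both Lemma~\ref{reverse} and
Lemma~\ref{intersect} hold.

\begin{lemma}\label{cover}
Let $\nu$ be a Radon measure satisfying \eqref{rev}, with $0\in\supp\nu$. If
discs $D_j=\D(z_j,r_j)$ cover $\nu$-almost all of $\D$, then
$\sum r_j^\kappa>1/200$.
\end{lemma}

\begin{proof}
Assume the contrary. Consider the measure $\tau=\sum r_j^\kappa\delta_{z_j}$,
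and put
$$
s_j=\sup\{s:\tau(\D(z_j,s))\ge s^\kappa/8\},\qquad B_j=\D(z_j,s_j).
$$
Then $r_j\le s_j\le1/25$ and $\tau(B_j)\ge s_j^\kappa/8$. By Vitali's lemma,
$\bigcup B_j$ is covered by discs whose diameters sum to at most
$80/200<1/2$. So, for some $t\in(\frac14,\frac34)$, the circle $|z|=t$ misses
all the $B_j$. Let $I=\{j:B_j\subset\D_t\}$, and let $Q$ be the supremum of
$\nu(D_j)/r_j^\kappa$ over $j\in I$. It is finite by \eqref{rev}.

Suppose that $j\in I$ and that $D_l$ meets $B_j$. Then $l\in I$. Also
$r_l\le s_j$, since otherwise $\tau(\D(z_j,2r_l))\ge r_l^\kappa$ would
contradict the definition of $s_j$. Therefore
$$
\nu(B_j)\le Q\,\tau(2B_j)\le Q\,s_j^\kappa/4,
$$
and \eqref{rev} gives $\nu(D_j)\le Q\,r_j^\kappa/2$. Thus $Q=0$ and
$\nu(\D_t)=0$, a contradiction.
\end{proof}

\begin{proposition}\label{thick}
Let $\xi:\C\to X$ satisfy $\xi^*T^-=0$, and put $\nu=\xi^*T^+$. Then $Y(\xi)$
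is thick at each point of $\supp\nu$ on all scales, with a constant independent
of $\xi$. In particular, $\supp\nu$ is the closure of $Y(\xi)$.
\end{proposition}

\begin{proof}
Call a disc $\D(z,r)$ {\it doubling} if $0<\nu(\D(z,4r))\le64\,\nu(\D(z,r))$.
We claim that for a doubling disc the $\kappa$-content of
$Y(\xi)\cap\D(z,2r)$ is at least $\eta r^\kappa$, with a universal
$\eta\in(0,1)$.

If not, we rescale and compose with iterates of $f$. This gives maps
$\xi_j:\D_4\to X$ with $\xi_j^*T^-=0$, whose $T$-mass is at most $\e_0$ on
$\D_4$ and at least $\e_0/64\lambda$ on $\D$, and for which the content of
$Y(\xi_j)\cap\D_2$ tends to $0$. By Lemma~\ref{brody}, we may suppose that the
maps $\pi\xi_j$ converge locally uniformly. The measures $\xi_j^*T^+$ then
converge to a measure with continuous potential, hence without atoms, that
charges $\overline\D$. In particular, the limit map is not constant. So there
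is a small disc of positive limit measure in $\D_2$ on which the limit map
avoids the finite set $\pi(E)$. On this disc the maps $\xi_j$ themselves
converge, and Lemma~\ref{intersect} gives a contradiction.

Now let $0\in\supp\nu$. By an affine change of parameter, it is sufficient to
bound the content of $Y(\xi)\cap\D_2$ from below. Cover this set by discs
$\D(z_j,r_j)$ and put $\tau=\sum r_j^\kappa\delta_{z_j}$. For $\nu$-almost
every $z\in\D$ there is a doubling disc $\D(z,r)$ with $r<1/2$, because the
points at which $\nu(\D(z,r))=O(r^3)$ form a $\nu$-null set. If a disc
$\D(z_j,r_j)$ with $r_j\ge r$ meets $\D(z,2r)$, put $s=3r_j$. Otherwise, put
$s=3r$. In both cases $\tau(\D(z,s))\ge\eta s^\kappa/3$. By Vitali's lemma,
$\nu$-almost all of $\D$ is then covered by a set of $\kappa$-content at most
$15\eta^{-1}\sum r_j^\kappa$. Lemma~\ref{cover} gives
$\sum r_j^\kappa\ge\eta/3000$.

The last statement now follows from Lemma~\ref{in-support}.
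\end{proof}

\section{Escape rates}\label{escape}

From here until the end of Section~\ref{proof-K3} we make assumption A. The
constants are allowed to depend on the horseshoe. We treat unstable manifolds;
the stable case is obtained by passing to $f^{-1}$.

\subsection{Three traces}\label{traces}
For $x\in\L$ we put
$$
Z^u_x=(\xi^u_x)^{-1}(\L),\qquad K^u_x=\supp(\xi^u_x)^*T^+,\qquad
J^u_x=(\xi^u_x)^{-1}(J^*).
$$
Each of these families of closed sets satisfies $F_{fx}=a_xF_x$. The set
$Y(\xi^u_x)\cap Z^u_x$ is dense in $Z^u_x$, since $\L$ is a mixing subshift
containing $\L_0$. Also $Y(\xi^u_x)\subset J^u_x$ by Lemma~\ref{enlarge}. So
Proposition~\ref{thick} gives
$$
0\in Z^u_x\subset K^u_x\subset J^u_x.
$$
By \eqref{markov} and Proposition~\ref{thick}, both $Z^u_x$ and $K^u_x$ are
uniformly thick at each of their points on all scales.

\subsection{Nets}\label{nets}
A {\it net of scale $s$} is a connected set $\NN\subset\{s/16<|z|<s\}$ that
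consists of a polygonal Jordan curve in $\{s/2<|z|<s\}$ surrounding $0$, and of
a polygonal arc joining this curve to $\D_{s/8}$. Two nets meet whenever the
ratio of their scales is between $2$ and $4$.

\begin{lemma}\label{net}
There exist $\rho\in(0,1/100)$ and $C$ such that, for all $x\in\L$ and $s>0$,
there is a net $\NN(s)$ of scale $s$ and of length at most $Cs$, at distance
more than $5\rho s$ from $J^u_x\cup\partial\D_s$.
\end{lemma}

\begin{proof}
The complement of a closed totally disconnected subset of $\C$ contains nets of
all scales. A net that misses $J^u_x$ also serves for all nearby pairs $(x,s)$.
So the claim holds, by compactness, for $s$ in any compact interval. The
relation $J^u_{fx}=a_xJ^u_x$ extends it to all $s$.
\end{proof}

For a closed set $F\subset\C$ and $z\in\D_R$, let $u_{F,R}(z)$ be the
probability that a Brownian path from $z$ reaches $\partial\D_R$ without
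meeting $F$ before. We put
$$
e_F(r,R)=\sup\nolimits_{\D_r}u_{F,R},\qquad r\le R.
$$
If $F$ is thick at each of its points, then $u_{F,R}$ is continuous, and it is
the largest subharmonic function on $\D_R$ that is at most $1$ everywhere and
at most $0$ on $F$.

\begin{lemma}\label{mult}
For all $x\in\L$, all closed $F\subset J^u_x$, and all $r\le s\le R$,
$$
c\,e_F(r,s)\,e_F(s,R)\le e_F(r,R)\le e_F(r,s)\,e_F(s,R),\qquad e_F(r,2r)\ge c.
$$
\end{lemma}

\begin{proof}
The upper bound is the Markov property. Put $u=u_{F,R}$. We claim that
$u\ge c\,e_F(s,R)$ on $\NN(s)$.

If $s\le R/2$, the curve of $\NN(2s)$ surrounds $\D_s$. So $u\ge e_F(s,R)$ at
some point of this curve, and we apply Harnack's inequality along
$\NN(s)\cup\NN(2s)$. If $s>R/2$, then even $u\ge c$ on $\NN(s)$. Indeed, the
connected set $\NN(s)\cup\NN(2s)\cup\NN(4s)$ leaves $\D_R$, has length at most
$CR$, and stays at distance at least $cR$ from $F$. The case $s=R=2r$ gives
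$e_F(r,2r)\ge c$.

If $r\le s/2$, a path from $\D_r$ to $\partial\D_s$ has to cross the curve of
$\NN(s)$, and the lower bound follows from the claim. If $r>s/2$, it follows
because $\NN(s)$ meets $\D_r$.
\end{proof}

In particular, multiplying $r$ or $R$ by a bounded factor changes $e_F(r,R)$ by
a bounded factor.

\subsection{The rates and their semicontinuity}\label{rates}
For $F=Z,K,J$ we put
$$
\ell^u_{F,n}(x)=-\log e_{F^u_x}\bigl(|a_n(x)|^{-1},1\bigr),\qquad
\ell^s_{F,n}(x)=-\log e_{F^s_x}\bigl(|b_n(f^{-n}x)|,1\bigr).
$$
By Lemma~\ref{mult}, these functions are bounded for each $n$, and
$$
0\le\ell^u_{F,n+k}-\ell^u_{F,n}-\ell^u_{F,k}\circ f^n\le C.
$$
So, for each invariant measure $m$ on $\L$, there is a number $p^u_F(m)$, the
{\it escape rate}, such that
\begin{equation}\label{rate}
n\,p^u_F(m)-C\le\int\ell^u_{F,n}\,dm\le n\,p^u_F(m)\qquad\text{for all }n.
\end{equation}
If $m$ is ergodic, then $\ell^u_{F,n}/n\to p^u_F(m)$ almost everywhere, by
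Kingman's theorem.

We have $0<p^u_Z\le p^u_K\le p^u_J<\infty$, where positivity comes from
\eqref{decay}. The rates do not depend on the speed of the parametrizations.
The rates $p^u_K(m)$ and $p^u_J(m)$ do not depend on the horseshoe that carries
$m$ either. Replacing $f$ by $f^k$ multiplies all the rates, as well as $h(m)$,
by $k$.

\begin{lemma}\label{semi}
$(1)$ On the space of invariant measures of a given horseshoe, $p^u_Z$ is lower
semicontinuous and $p^u_J$ is upper semicontinuous.

$(2)$ Let $m$ be an invariant measure on $\L$, and let $Z_j$ denote the traces
of the horseshoes $\L_j$ of Lemma~\ref{enlarge}. Then
$p^u_{Z_j}(m)\to p^u_K(m)$.
\end{lemma}

\begin{proof}
(1) Let $x_j\to x$. By the local product structure, each point of $Z^u_x$ is a
limit of points of $Z^u_{x_j}$. By \eqref{decay}, the functions
$u_{Z^u_{x_j},1}$ are locally equicontinuous. Their limits are subharmonic and
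vanish on $Z^u_x$, so they are at most $u_{Z^u_x,1}$. Hence $\ell^u_{Z,n}$ is
lower semicontinuous.

A Brownian path that reaches $\partial\D_2$ without meeting $J^u_x$ does not
meet $J^u_{x_j}$ before leaving $\D$, if $j$ is large. By Fatou's lemma and
Lemma~\ref{mult},
$$
\limsup\ell^u_{J,n}(x_j)\le\ell^u_{J,n}(x)+C,
$$
with $C$ independent of $n$. Both claims now follow from \eqref{rate}.

(2) For $x\in\L$, the functions $u_{(Z_j)^u_x,1}\ge u_{K^u_x,1}$ decrease to a
subharmonic function that vanishes on $Y(\xi^u_x)\cap\D$. By
Proposition~\ref{thick} and \eqref{decay}, it vanishes on $K^u_x\cap\D$. So it
equals $u_{K^u_x,1}$, and the convergence is locally uniform by Dini's theorem.
Thus $\ell^u_{Z_j,n}$ increases to $\ell^u_{K,n}$ on $\L$. By \eqref{rate},
$\lim p^u_{Z_j}(m)\ge p^u_K(m)-C/n$ for each $n$.
\end{proof}

\section{Transport of mass along unstable manifolds}\label{transport}

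In this section and the next one we fix a horseshoe $\L$ and a Markov measure
$m$ on it. Replacing $f$ by an iterate, we suppose that $|a_x|\ge4$ and
$|b_x|\le1/4$.

\subsection{Charts}
We slow down all the parametrizations by a small constant factor $s$. In local
coordinates on $X$, chosen to depend on $x$ in a locally constant way, we put
$$
\Phi_x(z,w)=\xi^u_x(z)+\xi^s_x(w)-x.
$$
In these charts $f$ is linear on both axes. Hence on $\D_4\times\D_4$ it has
the form $(a_xz,b_xw)+zw\,O(s)$, and similarly for $f^{-1}$. Along an orbit
that stays in the charts, the relative errors are bounded by geometric series.
So, for small $s$, the map $\Phi_{f^nx}^{-1}f^n\Phi_x$ has the form
\begin{equation}\label{linear}
(z,w)\mapsto\bigl(a_n(x)z(1+\epsilon_1),\ b_n(x)w(1+\epsilon_2)\bigr),\qquad
|\epsilon_1|,|\epsilon_2|\le1/100,
\end{equation}
for $|a_n(x)z|<3$ and $|w|<3$. Its inverse has the analogous form for $|z|<3$
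and $|w|<3|b_n(x)|$.

We also take $s$ so small that the following holds. Estimate \eqref{markov} is
valid. The points of $\L\cap\xi^u_x(\D_4)$ have the same symbols as $x$ at all
times $\le0$. For each $y\in Z^s_x\cap\overline\D_{1/4}$, the local unstable
manifold through $(0,y)$ is a graph $w=\phi_y(z)$ with
$\phi_y:\D\to\D_{1/2}$. These graphs are pairwise disjoint.

We fix nets of scale $1$ as in Lemma~\ref{net}, locally constant in $x$. We
denote by $\CC_x$ the Jordan curve of the net, by $z_x$ a marked point on it,
and by $\Delta_x$ the $\rho$-neighborhood of $\CC_x$. For $0<\delta\le1$ we put
$$
M(x,\delta)=\int_{\Delta_x\times\D_\delta}\Phi_x^*T^+\wedge dd^c(|z|^2+|w|).
$$
The exponent $1$ of $|w|$ is intentional: it will absorb the changes of charts.

\begin{lemma}\label{positive}
For each $x$, we have $M(x,\delta)\to0$ as $\delta\to0$. For $m$-almost every
$x$, we have $M(x,\delta)>0$ for all $\delta$.
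\end{lemma}

\begin{proof}
The first claim holds because a product of currents with bounded potentials
does not charge the curve $w=0$.

Almost every $x$ is backward recurrent and lies outside $E$. If
$M(x,\delta)=0$ for such an $x$, then $T^+$ vanishes near $q=\xi^u_x(z_x)$. The
backward orbit of $q$ accumulates at $x$, so $q\notin E$. By \eqref{linear},
$\|Df^{-n}(q)\|\to\infty$. Since $\pi$ is an immersion near $x$, this
contradicts Lemma~\ref{recurrence}.
\end{proof}

\subsection{Barriers}
We put $\delta_k(x)=|b_k(f^{-k}x)|$, and abbreviate $e_{Z^s_x}$ to $e_x$. By
\eqref{decay},
\begin{equation}\label{e-decay}
e_x(r,R)\le C\,(r/R)^\kappa.
\end{equation}

\begin{lemma}\label{barrier}
There exists $c_1>0$ such that for each $P\in(0,1)$ there are $\eta>0$ and
$k_0$ with the following property. Let $x\in\L$, $k\ge k_0$,
$\delta=\delta_k(x)$, $0<r\le1/24$, and let $L\subset\L$ be compact. Assume
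that
$$
e_x(3r\delta,\delta/8)\le c_1P,\qquad \sigma_{f^{-k}x}(f^{-k}L)\ge1-\eta.
$$
Then there is a bounded plurisubharmonic function $g\ge0$ on
$\D\times\D_\delta$ such that:
\begin{enumerate}
\item $g\le P$ for $|w|\le r\delta$, and $g\ge1$ for $|w|\ge3\delta/4$;
\item $dd^cg$ is an integral of graphs over $\D$, each of which is contained in
$\Phi_x^{-1}\xi^u_y(\D_2)$ for some $y\in L\cap\xi^s_x(\D_\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e-decay}, we may increase $r$ so that it is bounded from below in
terms of $P$. Put $x'=f^{-k}x$ and
$$
Y=\{y\in\overline\D_{1/4}:\xi^s_{x'}(y)\in f^{-k}L\}.
$$
Fix a small $\tau>0$. If $\eta$ is small in terms of $\tau$, then $Y$ carries
at least half of the $\sigma_{x'}$-measure of each disc centered on
$Z^s_{x'}\cap\D_{1/8}$ with radius in $[\tau,1/8]$. By \eqref{markov}, $Y$ is
then thick at these centers on the scales $[\tau,1/8]$, with a constant
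independent of $\tau$. In particular, $\capa Y\ge c$.

Let $\sigma_Y$ be the equilibrium measure of $Y$, and $G_Y$ its Green function
with pole at infinity. Then $G_Y\le C$ on $\D$. By \eqref{decay},
$G_Y\le C\tau^\kappa$ on $Z^s_{x'}\cap\D_{1/8}$. Hence
\begin{equation}\label{GY}
G_Y\le C\tau^\kappa+C\,e_{x'}(3r,1/8)\le C\tau^\kappa+Cc_1P
\quad\text{on }\D_{3r}.
\end{equation}

In the chart of $x'$, consider the plurisubharmonic function
$$
g_0(z,w)=\int\log|w-\phi_y(z)|\,d\sigma_Y(y)-\log\capa Y,\qquad |z|\le1/100.
$$
By Harnack's inequality,
$-\log|\phi_y(z)-\phi_{y'}(z)|\le-(1+3|z|)\log|y-y'|$. So
$g_0\ge3|z|\log\capa Y\ge-C|z|$ at the points $w=\phi_{y'}(z)$, $y'\in Y$. By
the maximum principle for logarithmic potentials, $g_0\ge-C|z|$ for all $w$.

Next, $|\phi_y(z)-y|\le|z|$ by Schwarz's lemma, so that
$$
\log|w-\phi_y(z)|\le\log\max\{|w-y|,r\}+|z|/r.
$$
Thus $g_0(z,w)-|z|/r$ is at most the mean of $G_Y$ over $\partial\D(w,r)$. For
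$|w|<2r$ this mean is bounded by \eqref{GY}. Finally, for $|w|\ge0.74$ we have
$g_0\ge\log(0.48/0.25)>1/2$.

By \eqref{linear}, the map $\Phi_{x'}^{-1}f^{-k}\Phi_x$ sends
$(z,w)\in\D\times\D_\delta$ to a point $(z',w')$ with $|z'|\le2\cdot4^{-k}$,
where $w'$ equals $w/b_k(x')$ up to a relative error $1/100$. We put
$g(z,w)=2g_0(z',w')+C4^{-k}$, with $C$ such that $g\ge0$. Then (1) holds if
$c_1$ is small, and if $\tau$ and $4^{-k_0}$ are small in terms of $P$.

By Rouch\'e's theorem, each curve $w'=\phi_y(z')$ is a graph over $\D$. It is a
piece of the unstable manifold through $\hat y=f^k\xi^s_{x'}(y)\in L$. For
large $k$, the disc $\Phi_x^{-1}\xi^u_{\hat y}(\D_2)$ is close to
$\D_2\times\{0\}$. So it also contains a graph over $\D$ through this point,
and the two graphs coincide. This proves (2).
\end{proof}

\subsection{The transport inequality}
Let $\Omega\subset\D$ be an open set that is regular for the Dirichlet problem
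and contains the $3\rho$-neighborhood of $\CC_x$. Let
$B_i=\overline\D(z_i,r_i)$ be finitely many discs such that the $4B_i$ are
disjoint and lie in $\Omega\cap\D_{1/4}$. We denote by $\omega$ the harmonic
measure of $\bigcup B_i$ in $\Omega$, extended by $1$ on the $B_i$ and by $0$
outside $\Omega$.

\begin{proposition}\label{carry}
There exist $c_0\in(0,1)$ and $C_0$, independent of $x$, $\Omega$, and the
$B_i$, with the following property. Assume that $P=\omega(z_x)>0$. On
$\D\times\D_\delta$, let $S$ be a closed positive current with continuous
potential, and let $0\le\psi\le2$ be continuous and plurisubharmonic. Let
$g\ge0$ be bounded and plurisubharmonic, with
$$
g\le c_0P\ \text{ for }|w|\le r\delta,\qquad
g\ge1\ \text{ for }|w|\ge\tfrac34\delta,\qquad
dd^cg\wedge S=0\ \text{ over }\{\omega>c_0P\}.
$$
Then
$$
\int_{\Delta_x\times\D_{r\delta}}S\wedge dd^c\psi\le C_0Q,\quad\text{where}\quad
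Q=\max_i\ r_i^{-2}\!\int_{4B_i\times\D_\delta}S\wedge dd^c|z|^2.
$$
\end{proposition}

\begin{proof}
There are only finitely many curves $\CC_x$. So Harnack's inequality gives
$c_0$ such that $10c_0P\le\omega\le P/c_0$ on the $2\rho$-neighborhood of
$\CC_x$. Put
$$
v=\omega(z)+c_0P(\psi-4),\qquad \Psi=\max\{v,g\}-g.
$$
Then $0\le\Psi\le1$, and $\Psi$ vanishes both for $|w|\ge\frac34\delta$ and
over $\{\omega<2c_0P\}$. Thus the direct image $U$ of $\Psi S$ under
$(z,w)\mapsto z$ is a well-defined non-negative distribution on $\D$. Over
$\{\omega>c_0P\}\sm\bigcup B_i$, the function $v$ is plurisubharmonic, and
$$
dd^c(\Psi S)=dd^c\max\{v,g\}\wedge S\ge0.
$$
Hence $U$ is a subharmonic function on $\D\sm\bigcup B_i$, and it vanishes on
$\{\omega<2c_0P\}$.

On $\partial(2B_i)$, the mean value inequality gives $U\le CQ$. Comparison with
the annulus $4B_i\sm B_i$ gives $\omega\ge1/2$ there. By the maximum principle,
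$U\le2CQ\,\omega$ outside $\bigcup2B_i$. In particular, $0\le U\le CQP$ on the
$2\rho$-neighborhood of $\CC_x$, and therefore $dd^cU(\Delta_x)\le CQP$.

On the other hand, on $\Delta_x\times\D_{r\delta}$ we have $v\ge6c_0P>g$, so
that $dd^c(\Psi S)=c_0P\,dd^c\psi\wedge S$ there. It remains to divide by $P$.
\end{proof}

\subsection{Changing the charts}\label{change}
We fix $j_0$ so large that the following holds. If $x,x'\in\L$ have the same
symbols at all times $\le j_0$, then $\Phi_{x'}^{-1}\Phi_x$ is within $1/100$
of the identity in $C^1(\D_2\times\D_2)$. The sets of points with given symbols
at all times $\le j_0$ are called {\it plaques}.

Let $N$ be large, and let $x_i$ be points in the plaque of $x$. We write
$\xi^u_{x_i}(\zeta)=\xi^u_x(\beta_i+\alpha_i\zeta)$ and put
\begin{equation}\label{targets}
t_i=\alpha_i/a_N(x_i),\qquad
B_i=\overline\D\bigl(\beta_i+t_iz_{f^Nx_i},\ \rho|t_i|/8\bigr).
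\end{equation}
Thus $f^N\xi^u_x(\beta_i+t_i\zeta)=\xi^u_{f^Nx_i}(\zeta)$.

\begin{lemma}\label{step}
Let $N$ be large, and let $\delta$ be small in terms of $N$. Assume that the
discs \eqref{targets}, the current $S=\Phi_x^*T^+$, and some $\Omega,g,r$
satisfy the hypotheses of Proposition~\ref{carry}. Then
$$
M(x,r\delta)\le\max_i\ M\bigl(f^Nx_i,\ 2|b_N(x_i)|\delta\bigr).
$$
\end{lemma}

\begin{proof}
Put $\zeta=(z-\beta_i)/t_i$, and let
$(z',w')=\Phi_{f^Nx_i}^{-1}f^N\Phi_x(z,w)$. For $|\zeta|\le2$ and small $w$, we
have $|w'|\le2|b_N(x_i)w|$ and $\zeta=z'+w'G(z',w')$. Here $G$ is holomorphic
and bounded in $C^1$ in terms of $N$. So, for small $\delta$, the set
$4B_i\times\D_\delta$ is sent into
$\Delta_{f^Nx_i}\times\D_{2|b_N(x_i)|\delta}$, and on its image
$$
dd^c|\zeta|^2\le3\,dd^c|z'|^2+C_N\,dd^c|w'|^2\le4\,dd^c(|z'|^2+|w'|).
$$
The second inequality holds because $4|w'|-C_N|w'|^2$ is subharmonic near $0$.
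Since $(f^N)^*T^+=\lambda^NT^+$, we get
$$
Q\le256\,\rho^{-2}\lambda^{-N}\max_i\ M\bigl(f^Nx_i,\ 2|b_N(x_i)|\delta\bigr).
$$
It remains to apply Proposition~\ref{carry} with $\psi=|z|^2+|w|$, and to take
$\lambda^N\ge256\,\rho^{-2}C_0$.
\end{proof}

\section{Proof of Theorem \ref{gap}}\label{proof-gap}

By symmetry, it is sufficient to prove the first inequality. We put
$p=p^u_K(m)$, $h=h(m)$, and $\gamma=\frac13\min\{h,p\}$. We choose, in this
order, a number $\e\in(0,\gamma)$, a large even integer $N=2n$, and a small
$t>0$. Constants without a subscript $N$ do not depend on these choices.

\subsection{Height and depth}
We define the {\it height} and the {\it depth} of $x\in\L$ by
$$
H(x)=\inf\{\delta\in(0,1]:M(x,\delta)>t\},\qquad d(x)=-\log e_x(H(x),1),
$$
with $H(x)=1$ if there is no such $\delta$. By Lemma~\ref{positive}, we have
$H>0$ and $0\le d<\infty$ everywhere, and $H\to0$ almost everywhere as $t\to0$.

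For $P\in(0,1)$, let $\delta(x,P)$ be the smallest of the numbers
$\delta=\delta_k(x)$, $k\ge1$, that satisfy
$$
\delta\ge48H(x),\qquad e_x(6H(x),\delta/8)\le c_0c_1P.
$$
By \eqref{e-decay}, it exists when $H(x)$ is small in terms of $P$, and it is
then at most $C_PH(x)$. For $\delta=\delta(x,P)$ and $r=2H(x)/\delta$, we have
$M(x,r\delta)>t$, and the first hypothesis of Lemma~\ref{barrier} holds with
$c_0P$ in place of $P$.

We say that $x$ is {\it $P$-good} if $\delta(x,P)$ exists and
$$
H(f^Nx)\le2\,|b_N(x)|\,\delta(x,P).
$$

\begin{lemma}\label{gain}
If $x$ is $P$-good, then $d(f^Nx)-d(x)\ge\ell^s_{Z,N}(f^Nx)+\log P-C$.
\end{lemma}

\begin{proof}
Put $\delta=\delta(x,P)$. Its minimality and Lemma~\ref{mult} give
$e_x(H(x),2\delta)\ge cP$. By the lower bound in the same lemma,
$-\log e_x(2\delta,1)\ge d(x)+\log P-C$. Since $Z^s_{f^Nx}=b_N(x)Z^s_x$, the
upper bound gives
$$
d(f^Nx)\ge-\log e_{f^Nx}\bigl(2|b_N(x)|\delta,1\bigr)
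\ge-\log e_x(2\delta,1)+\ell^s_{Z,N}(f^Nx).\qedhere
$$
\end{proof}

\subsection{A rough estimate for all points}

\begin{lemma}\label{rough}
There exist $C_1$ and $H_N>0$, independent of $t$, such that each $x\in\L$ with
$H(x)\le H_N$ is $P_1$-good, where $P_1=e^{-C_1N}$.
\end{lemma}

\begin{proof}
In \eqref{targets} we take the single point $x_1=x$. By Lemma~\ref{net}, the
curves $\CC_x$ and $t_1\CC_{f^Nx}$ are joined by a chain of at most $CN$ nets,
the ratios of consecutive scales being between $2$ and $4$. Let $\Omega$ be a
smoothly bounded domain that contains the closed $3\rho s$-neighborhoods of
these nets, $s$ being the scale, and lies in the union of their
$4\rho s$-neighborhoods. By Harnack's inequality, $\omega(z_x)>e^{-C_1N}$ for a
suitable $C_1$.

The compact set $\Phi_x(\overline\Omega\times\{0\})$ misses $J^*$. This
property and the bound on $\omega(z_x)$ persist, with the same $\Omega$, when
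$x$ varies slightly. By compactness, there is $\delta^*_N>0$ such that for each
$x\in\L$ one can choose $\Omega$ with
$\Phi_x(\Omega\times\D_{\delta^*_N})\cap J^*=\varnothing$.

Now let $H(x)$ be small in terms of $N$, and put $\delta=\delta(x,P_1)$. We
take the function $g$ given by Lemma~\ref{barrier} for $c_0P_1$ and $L=\L$.
Since $K^u_y\subset J^u_y$ for all $y\in\L$, we have
$dd^cg\wedge\Phi_x^*T^+=0$ over $\Omega$. Lemma~\ref{step} gives
$M(f^Nx,2|b_N(x)|\delta)>t$, as required.
\end{proof}

\subsection{A finer estimate for most points}
Here we use many target discs at once. This is where the entropy enters.

\begin{lemma}\label{fine}
Put $P_2=e^{-(p-\gamma+2\e)N}$. If $N$ is large, and $t$ is small in terms of
$N$, then the $P_2$-good points form a set of measure at least $1-4\e$.
\end{lemma}

\begin{proof}
By Lusin's theorem, there is a compact set $L\subset\L$ with $m(L)>1-\e$ on
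which $y\mapsto K^u_y\cup\{\infty\}$ is continuous for the Hausdorff distance
on the sphere. By the martingale convergence theorem,
\begin{equation}\label{density}
\sigma_{f^{-k}x}(f^{-k}L)\to1\ \text{ as }k\to\infty,
\quad\text{for almost every }x\in L.
\end{equation}
Consider the points $x\in L$ that satisfy \eqref{density} and the inequalities
\begin{equation}\label{typical}
\ell^u_{K,N}(x)\le(p+\e)N,\qquad
\ell^u_{K,n}(f^nx)\ge(p-\e)n,\qquad
m([x]_n)\le e^{-(h-\e)n},
\end{equation}
where $[x]_n$ is the cylinder given by the symbols of $x$ at the times
$0,\dots,n$. By the theorems of Kingman and Shannon--McMillan--Breiman, these
points form a set of measure more than $1-2\e$ if $N$ is large. Let $V$ be its
subset on which $\delta(x,P_2)$ exists and is below a positive threshold. This
threshold depends on $x$ and $N$, but not on $t$, and is specified in Step 2.
For small $t$ we have $m(V)>1-3\e$.

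Put $I=\lceil e^{\gamma N}\rceil$. We claim that {\it among any $I$ points
$x_1,\dots,x_I\in V$ that lie in one plaque and have distinct cylinders
$[x_i]_n$, at least one is $P_2$-good.} This implies the lemma. Indeed, in each
plaque the points of $V$ that are not $P_2$-good then have conditional measure
at most $CIe^{-(h-\e)n}$, which is less than $\e$ for large $N$.

To prove the claim, let $x$ be one of the points $x_i$ for which
$\delta=\delta(x_i,P_2)$ is the smallest. We take $\Omega=\D\sm K^u_x$, which
is regular by Section~\ref{traces}, and the discs \eqref{targets}. Their
centers are denoted by $z_i$.

\smallskip
{\it Step 1: $\omega(z_x)\ge P_2$.}
Let $\omega_i$ be the harmonic measure of the single disc $B_i$ in $\Omega$.
Let $G$ be the Green function of $\Omega$ with pole $z_x$, extended by $0$ to
$K^u_x$. By Harnack's inequality, $G\ge c$ on the curve of a net $\NN(1/2)$.
This curve surrounds $\D_{1/4}$ and lies in $\D(\beta_i,|\alpha_i|)$. So,
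inside it,
$$
G(z)\ge c\,u_{K^u_{x_i},1}\bigl((z-\beta_i)/\alpha_i\bigr).
$$
By Lemma~\ref{mult} and \eqref{typical}, the supremum of $G$ over
$\D(\beta_i,|t_i|/2)$ is at least $ce^{-(p+\e)N}$. The curve
$\beta_i+t_i\CC_{f^Nx_i}$ surrounds this disc and passes through $z_i$. Hence
$G(z_i)\ge ce^{-(p+\e)N}$, by the maximum principle and Harnack's inequality.
The Green function with pole $z_i$ is at most $CN$ on $\partial B_i$. By the
symmetry of the Green function,
$$
\omega_i(z_x)\ge cN^{-1}e^{-(p+\e)N}.
$$

Put $s_j=|\alpha_j/a_n(x_j)|$. For $i\ne j$ we have
$\beta_i\notin\D(\beta_j,4s_j)$, since the cylinders of $x_i$ and $x_j$ are
distinct. Thus the discs $\D(\beta_j,s_j)$ are disjoint, and
$4B_j\subset\D(\beta_j,|t_j|)\subset\D(\beta_j,s_j)$. For $i\ne j$, the
function $\omega_i$ is subharmonic on $\D(\beta_j,s_j)$ and vanishes on
$K^u_x$. Hence
$$
\omega_i\le\exp\bigl(-\ell^u_{K,n}(f^nx_j)\bigr)\le e^{-(p-\e)n}\le1/I
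\quad\text{on }B_j.
$$
Therefore $\sum\omega_i\le2$ on $\bigcup B_j$, and the maximum principle gives
$\omega\ge\frac12\sum\omega_i$. For large $N$ we obtain
$\omega(z_x)\ge cIN^{-1}e^{-(p+\e)N}\ge P_2$.

\smallskip
{\it Step 2: the barrier.}
The discs $B_i$ are at distance at least $e^{-CN}$ from $K^u_x$. So, by
\eqref{decay}, the set $\{\omega>c_0P_2\}$ is at distance at least $\eta_N>0$
from $K^u_x$, where $\eta_N$ does not depend on the points $x_i$. We choose the
threshold in the definition of $V$ so that, for each $\delta=\delta_k(x)$ below
it, three conditions hold:
\begin{itemize}
\item $\delta$ is small enough for Lemma~\ref{step};
\item $k$ and $L$ satisfy the hypotheses of Lemma~\ref{barrier} for $c_0P_2$,
which is possible by \eqref{density};
\item for each $y\in L\cap\xi^s_x(\D_\delta)$, the $z$-projection of
$\Phi_x^{-1}\xi^u_y(K^u_y\cap\D_2)$ lies within distance $\eta_N/2$ of $K^u_x$,
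which is possible by the choice of $L$.
\end{itemize}
Then the function $g$ of Lemma~\ref{barrier} satisfies
$dd^cg\wedge\Phi_x^*T^+=0$ over $\{\omega>c_0P_2\}$. By Step 1,
Lemma~\ref{step} applies. It gives an index $i$ with
$M(f^Nx_i,2|b_N(x_i)|\delta)>t$. Since $\delta\le\delta(x_i,P_2)$, the point
$x_i$ is $P_2$-good.
\end{proof}

\subsection{End of the proof}
On the set $\{H>H_N\}$ we have $d\le C_N$, and the measure of this set tends to
$0$ as $t\to0$. Define a bounded function $\chi$ on $\L$ as follows. It equals
$\ell^s_{Z,N}\circ f^N+\log P_2-C$ at the $P_2$-good points. It equals
$\ell^s_{Z,N}\circ f^N+\log P_1-C$ at the other points with $H\le H_N$. It
equals $-C_N$ elsewhere. By Lemmas~\ref{gain} and~\ref{rough},
$$
d\circ f^N-d\ge\chi.
$$
This forces $\int\chi\,dm\le0$. Otherwise, since $m$ is ergodic for $f^N$,
Birkhoff's theorem would give $d(f^{kN}x)\to\infty$ almost everywhere, contrary
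to Poincar\'e recurrence.

Letting $t\to0$, and using Lemma~\ref{fine} and \eqref{rate}, we obtain
$$
N\,p^s_Z(m)-(p-\gamma+2\e)N-4\e\,C_1N-C\le0.
$$
We divide by $N$, let $N\to\infty$, and then let $\e\to0$. This gives
$p^s_Z(m)\le p-\gamma$.\qed

\section{Proof of Theorems \ref{main} and \ref{rational}}\label{proof-main}

\subsection{Proof of Theorem \ref{main}}\label{proof-K3}
A closed subset of $\C$ that is not totally disconnected contains a continuum.
So it is sufficient to show that assumption A is contradictory.

For numbers $0<a<A$, call a pair $(\L,m)$, formed by a horseshoe and a Markov
measure on it, {\it admissible} if
$$
h(m)>a,\qquad p^u_K(m)>a,\qquad p^s_K(m)>a,\qquad p^u_J(m)+p^s_J(m)<A.
$$
We fix $a$ and $A$ so that some Markov measure on $\L_0$ gives an admissible
pair. For each admissible pair, the sum $\Sigma(m)=p^u_K(m)+p^s_K(m)$ is less
than $A$.

Let $(\L,m)$ be admissible. Choose $\e\in(0,a/6)$ such that $p^u_K(m)$ and
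$p^s_K(m)$ exceed $a+\e$. By Lemma~\ref{semi}(2), there is a horseshoe
$\L'\supset\L$ whose traces $Z'$ satisfy $p^u_{Z'}(m)>p^u_K(m)-\e$ and
$p^s_{Z'}(m)>p^s_K(m)-\e$. We approximate $m$ by Markov measures on $\L'$ as in
Section~\ref{horseshoes}. By Lemma~\ref{semi}(1), one of them, $m'$, satisfies
\begin{gather*}
h(m')>a,\qquad p^u_J(m')+p^s_J(m')<A,\\
p^u_{Z'}(m')>p^u_K(m)-\e,\qquad p^s_{Z'}(m')>p^s_K(m)-\e.
\end{gather*}
Since $p_K\ge p_{Z'}$, the pair $(\L',m')$ is admissible. Adding the two
inequalities of Theorem~\ref{gap} for this pair, we get
$$
\Sigma(m')\ge p^s_{Z'}(m')+p^u_{Z'}(m')+\tfrac23a>\Sigma(m)+\tfrac13a.
$$
Repeating this step, we reach an admissible pair with $\Sigma>A$, which is a
contradiction.\qed

\subsection{Proof of Theorem \ref{rational}}\label{proof-rational}
Suppose that $J^*$ is totally disconnected and that the surface is not
rational. By \cite{Ca1}, the automorphism descends to the minimal model, which
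is an abelian, a K3, or an Enriques surface. The measure of maximal entropy
does not charge curves, so it projects to the measure of maximal entropy of the
minimal model. The support of the latter is the image of $J^*$. It is a
countable union of totally disconnected compact sets, and being compact, it is
totally disconnected.

On an abelian surface this is impossible, since the measure of maximal entropy
is the Haar measure. On a K3 surface it contradicts Theorem~\ref{main}. An
automorphism of an Enriques surface lifts to the K3 cover, and the measure of
maximal entropy of the lift projects to that of the automorphism. Its support
is then totally disconnected too, which again contradicts
Theorem~\ref{main}.\qed

\section{Concluding remarks}

\subsection{The role of recurrence}
The invariant volume of $X$ is used only in Lemma~\ref{recurrence}, and it
enters the rest of the proof only through the positivity of $M(x,\delta)$. This
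positivity fails for a H\'enon horseshoe. There, the points of an unstable
manifold that lie outside $J^*$ escape to infinity.

\subsection{What remains open}
We do not know whether $J^*$ always coincides with the support of $T^++T^-$,
nor whether it always has positive volume. We do not know either whether it is
connected. Our argument needs paths in $X\sm J^*$ that approach a horseshoe
inside its stable and unstable manifolds. It says nothing when the traces of
$X\sm J^*$ on these manifolds have only bounded components.

\begin{thebibliography}{BLS}

\bibitem[An]{An}
{\sc D.V.~Anosov,}
{\em Extension of zero-dimensional hyperbolic sets to locally maximal ones.}
Sb. Math. 201 (2010), 935--946.

\bibitem[BLS]{BLS}
{\sc E.~Bedford, M.~Lyubich, J.~Smillie,}
{\em Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy
and laminar currents.}
Invent. Math. 112 (1993), 77--125.

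\bibitem[BT]{BT}
{\sc E.~Bedford, B.A.~Taylor,}
{\em A new capacity for plurisubharmonic functions.}
Acta Math. 149 (1982), 1--40.

\bibitem[Ca-1]{Ca1}
{\sc S.~Cantat,}
{\em Dynamique des automorphismes des surfaces projectives complexes.}
C. R. Acad. Sci. Paris S\'er. I Math. 328 (1999), 901--906.

\bibitem[Ca-2]{Ca2}
{\sc S.~Cantat,}
{\em Dynamique des automorphismes des surfaces K3.}
Acta Math. 187 (2001), 1--57.

\bibitem[Ca-3]{Ca3}
{\sc S.~Cantat,}
{\em Dynamics of automorphisms of compact complex surfaces.}
In: Frontiers in Complex Dynamics, Princeton University Press (2014), 463--514.

\bibitem[Ca-4]{Ca4}
{\sc S.~Cantat,}
{\em Automorphisms and dynamics: a list of open problems.}
Proceedings of the International Congress of Mathematicians, Rio de Janeiro
(2018).

\bibitem[CD]{CD}
{\sc S.~Cantat, C.~Dupont,}
{\em Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy.}
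J. Eur. Math. Soc. 22 (2020), 1289--1351.

\bibitem[Cao]{Cao}
{\sc J.~Cao,}
{\em Dynamics on projective K3 surfaces: Herman rings.}
arXiv:2609.38013.

\bibitem[DS]{DS}
{\sc T.-C.~Dinh, N.~Sibony,}
{\em Green currents for holomorphic automorphisms of compact K\"ahler manifolds.}
J. Amer. Math. Soc. 18 (2005), 291--312.

\bibitem[Du-1]{Du1}
{\sc R.~Dujardin,}
{\em Laminar currents and birational dynamics.}
Duke Math. J. 131 (2006), 219--247.

\bibitem[Du-2]{Du2}
{\sc R.~Dujardin,}
{\em A closing lemma for polynomial automorphisms of $\C^2$.}
arXiv:1709.01378.

\bibitem[Du-3]{Du3}
{\sc R.~Dujardin,}
{\em Saddle hyperbolicity implies hyperbolicity for polynomial automorphisms
of $\C^2$.}
arXiv:1806.10917.

\bibitem[FT-1]{FT1}
{\sc S.~Filip, V.~Tosatti,}
{\em Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics.}
Amer. J. Math. 143 (2021), 1431--1462.

\bibitem[FT-2]{FT2}
{\sc S.~Filip, V.~Tosatti,}
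{\em Gaps in the support of canonical currents on projective K3 surfaces.}
arXiv:2302.08633.

\bibitem[K]{K}
{\sc A.~Katok,}
{\em Lyapunov exponents, entropy and periodic orbits for diffeomorphisms.}
Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem[MR]{MR}
{\sc R.~Ma\~n\'e, L.F.~da Rocha,}
{\em Julia sets are uniformly perfect.}
Proc. Amer. Math. Soc. 116 (1992), 251--257.

\bibitem[Mc]{Mc}
{\sc C.T.~McMullen,}
{\em Dynamics on K3 surfaces: Salem numbers and Siegel disks.}
J. Reine Angew. Math. 545 (2002), 201--233.

\bibitem[Mo]{Mo}
{\sc A.~Moncet,}
{\em G\'eom\'etrie et dynamique sur les surfaces alg\'ebriques r\'eelles.}
Thesis, Universit\'e de Rennes 1 (2012).

\bibitem[R]{R}
{\sc T.~Ransford,}
{\em Potential Theory in the Complex Plane.}
Cambridge University Press (1995).

\bibitem[SD]{SD}
{\sc B.~Saint-Donat,}
{\em Projective models of K3 surfaces.}
Amer. J. Math. 96 (1974), 602--639.

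\bibitem[To]{To}
{\sc V.~Tosatti,}
{\em Ricci-flat metrics and dynamics on K3 surfaces.}
Boll. Unione Mat. Ital. 14 (2021), 191--209.

\end{thebibliography}
\end{document}
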